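\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),ref=(\roman*)}

\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\df}{def}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Uniform boundedness of rational points]{Uniform boundedness of rational points on subvarieties of abelian varieties over function fields}
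\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a curve $B$ in characteristic $0$, and let $X$ be a closed subvariety of a polarized abelian variety $A/K$. We prove that the number of non-special $K$-rational points of $X$ is bounded in terms of $\dim A$, $\deg X$ and the gonality of $B$. In particular, if $A$ has no isotrivial factor, then a uniformly bounded number of cosets contained in $X$ cover $X(K)$. The bound involves neither the Mordell--Weil rank nor the places of bad reduction. This establishes the function field form of the Caporaso--Harris--Mazur uniformity conjecture for subvarieties of abelian varieties of every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Caporaso, Harris and Mazur \cite{CHM97} discovered that Lang's conjecture on varieties of general type bounds the number of rational points on a curve of genus $g\ge2$ in terms of $g$ and the number field alone. Abramovich and Voloch \cite{AV96} obtained conditional statements of the same kind in higher dimension. The corresponding question in genus one concerns torsion points, and was answered by Mazur and Merel.

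Over function fields of characteristic $0$, finiteness is due to Manin \cite{Man63} and Grauert \cite{Gra65} for curves. Subvarieties of abelian varieties were treated by Buium \cite{Bui92} and Hrushovski \cite{Hru96}, among others. The bounds of Buium \cite{Bui93} and Hrushovski--Pillay \cite{HP00} depend on the Mordell--Weil rank, and that of Caporaso \cite{Cap02} depends on the number of singular fibers. The uniform Mordell--Lang theorem of Dimitrov--Gao--Habegger, K\"uhne and Gao--Ge--K\"uhne \cite{DGH21,Kuh21,GGK21} gives $c^{1+\operatorname{rank}A(K)}$ cosets. It is not known whether ranks are bounded, even for elliptic curves over $\C(t)$.

Looper and Yap \cite{LY26} recently settled the torsion problem over these fields. If $A/k(B)$ has trivial trace, then its rational torsion is bounded in terms of $\dim A$ and the gonality $\gon(B)$. Explicit bounds were then found by Gao--Gu \cite{GG26} and Huang \cite{Hua26}. We prove a uniformity theorem of this strength for all the rational points of a subvariety.

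Let $k$ be a field of characteristic $0$, let $B/k$ be a smooth projective geometrically integral curve, and put $K=k(B)$. For an abelian variety $A/K$, let $A_0\subseteq A_{\ovl K}$ be the largest abelian subvariety that is defined over $\ovl k$. We say that $A$ has \emph{no isotrivial factor} if $A_0=0$. A subvariety of $A_0$ is \emph{constant} if it is defined over $\ovl k$. A point $x$ of a closed subvariety $X\subseteq A$ is \emph{special} if $x+Z\subseteq X_{\ovl K}$ for some irreducible $Z\ni0$ of positive dimension which is either an abelian subvariety or constant. If $X$ is reducible, its degree is the sum of the degrees of its geometric components.

\begin{theorem}\label{Main}
There is an integer $N=N(g,d,\gon(B))$ with the following property. If $A/K$ is an abelian variety of dimension $g$, $L$ is an ample line bundle on $A$, and $X\subseteq A$ is a closed subvariety with $\deg_LX\le d$, then $X(K)$ contains at most $N$ non-special points.
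\end{theorem}

By a \emph{coset} we mean a translate of an abelian subvariety of $A_{\ovl K}$. Theorem \ref{Main} removes the rank from the uniform Mordell--Lang theorem.

\begin{theorem}\label{Cosets}
In the setting of Theorem \ref{Main}, suppose that $A$ has no isotrivial factor. There is an integer $N=N(g,d,\gon(B))$ such that $X(K)$ is covered by at most $N$ cosets contained in $X_{\ovl K}$, and such that $X(K)$ is either infinite or has at most $N$ elements.
\end{theorem}

The case of a curve in its Jacobian reads as follows.

\begin{corollary}\label{Curves}
A non-isotrivial smooth projective curve of genus $g\ge2$ over $K$ has at most $N(g,\gon(B))$ rational points.
\end{corollary}

Corollary \ref{Curves} is false in positive characteristic, by Concei\c{c}\~ao--Ulmer--Voloch \cite{CUV12}. Our constants are ineffective. The proof differentiates along $B$, so it does not apply to number fields.

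\subsection{Proof Strategy}
As in \cite{LY26}, Weil restriction reduces the problem to $K=\C(t)$, and we pass to the limit of a sequence of counterexamples along an ultrafilter. Here the limit is global, and retains the product formula and the derivation $D=d/dt$. Heights are divided by the degree of the Hodge bundle. We obtain a variety $X$ of positive dimension over a differential field $F$, with a dense set of rational points of bounded height. A second limit produces a generic point $x$ of this set.

Let $\mu$ be the Manin map of $A$. Its values on rational points are polynomials in $t$ of controlled degree, and differentiating a polynomial does not raise its degree. Hence the height of
\[
W_j=(\mu(x),D\mu(x),\dots,D^j\mu(x))
\]
is bounded \emph{independently of $j$}. On the other hand, we show in Section \ref{sec:Poles} that the poles of $W_j$, viewed as a function of the jet of $x$, become arbitrarily large as $j\to\infty$. The proof plays these two facts against each other.

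\subsection{Differential Equations}
We first have to put all the $W_j$ on a single variety $Y$ of finite dimension. In Section \ref{sec:ODE} we show that $x$ satisfies a determined system of differential equations, up to parameters of height zero, and that these parameters can be removed. The gain comes from the divergence of the harmonic series, as in the constructions of jet differentials by Green--Griffiths \cite{GG80} and Demailly \cite{Dem11}; see \cite{Cad26} for an algebraic proof of Demailly's theorem. The relative version that we need is proved by counting dimensions.

\subsection{Bogomolov's Lemma on Auxiliary Surfaces}
Since the $W_j$ have large degree and bounded height, we can use them to draw a curve $S\subseteq Y$ through unusually many of our points. The curve $S$ spreads out to a complex surface over $\PP^1$. An invariant differential on $A$ induces a rational $1$-form on this surface, and the points become integral curves of that form. Together they produce a big line bundle inside a sheaf of logarithmic $1$-forms, contradicting Bogomolov's lemma.

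The use of logarithmic forms to count the algebraic solutions of a first order equation goes back to Jouanolou \cite{Jou78}. It underlies the work of Bogomolov \cite{Bog77} and McQuillan \cite{McQ98} on surfaces. Higher order equations for entire curves on surfaces are studied in the recent preprints \cite{Ent26,Sha26}, whose results we do not use.

\section{Background}
In this section we collect the known results that we need. The \emph{locus} of a point over a field $F$ is the smallest closed subvariety defined over $F$ that contains it.

\subsection{Manin Maps}
Let $(F,D)$ be a differential field of characteristic $0$ and let $A\subseteq\PP^N_F$ be an abelian variety, with twisted jet groups $J^kA$. A \emph{Manin map} $\mu=(\mu_a)$ is a basis of $\Hom(J^kA,\bb G_a)$ for a fixed large $k$. We evaluate it on a point by evaluating it on the jet of that point. Since $\mu_a$ is a regular function on $J^kA$, we have the following.
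\begin{enumerate}
\item[(M)] On each standard affine chart of $A$, each $\mu_a$ is a polynomial over $F$ in the affine coordinates and their derivatives.
\end{enumerate}
Over a differentially closed extension $\mc U$ of $F$, the group $\ker\mu$ has finite differential dimension \cite{Bui92}. Define $A_0$ as in the introduction, using the constants of $\mc U$. The logarithmic derivative of $A_0$ extends to $A$ by Poincar\'e reducibility, so every point of $\ker\mu\cap A_0$ is constant.

\begin{theorem}[Buium \cite{Bui92}; see also \cite{Hru96}]\label{Buium}
Let $V\subseteq A_{\mc U}$ be an irreducible subvariety with finite stabilizer. If $V$ has Zariski dense intersection with a differential algebraic subgroup of finite dimension, then $V$ is contained in a translate of $A_0$.
\end{theorem}

\begin{corollary}\label{BuiumCor}
Let $F_1\subseteq\Omega$ be algebraically closed differential extensions of $F$, and let $y\in A(\Omega)$ have $\mu(y)$ defined over $F_1$. If the locus $V$ of $y$ over $F_1$ has finite stabilizer, then $V-y$ is a constant subvariety of $A_\Omega$.
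\end{corollary}

\begin{proof}
Take $\mc U\supseteq\Omega$. The differential specializations of $y$ over $F_1$ are dense in $V$ and lie in $y+\ker\mu$. By Theorem \ref{Buium}, $V-y\subseteq A_0$, so the constant points are dense in $V-y$. Thus $V-y$ is defined both over the constants of $\mc U$ and over $\Omega$, hence over the constants of $\Omega$.
\end{proof}

\subsection{The Hodge Bundle}\label{sec:Hodge}
Let $A$ be an abelian variety of dimension $g$ over $K=\C(t)$. Let $\omega_A$ be the rank $g$ bundle on $\PP^1$ of invariant differentials of its N\'eron model. Over $K'=K(A[3])$ the reduction is semistable, and the corresponding bundle $\omega'$ is nef by Griffiths' semipositivity theorem (see \cite{Bos04}). It is a subsheaf of full rank of the pullback of $\omega_A$, and the quotient is nonzero above every non-semistable place. Therefore $\omega_A$ is a sum of line bundles of non-negative degree, and
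\begin{equation}\label{eq:Hodge}
[K':K]\deg\omega_A\ \ge\ \deg\omega'+\#\{\text{non-semistable places of }A\}.
\end{equation}
By Zarhin's trick, $(A\times A^t)^4$ is principally polarized. It defines a $K'$-point of $\mc A_{8g,3}$, whose height for the ample Hodge line bundle of the Satake compactification is $8\deg\omega'$ \cite[Chapter V]{FC90}. Each place of bad reduction over $K'$ maps to the boundary. So $A$ has $O_g(\deg\omega_A)$ places of bad reduction.

If $\deg\omega_A=0$, then the moduli point is constant and $K'/K$ is unramified. Hence $K'=K$ and $A$ is constant.

\subsection{Three Geometric Theorems}

\begin{theorem}[Kawamata \cite{Kaw80}]\label{Kawamata}
In characteristic $0$, let $V$ be an irreducible subvariety of an abelian variety with finite stabilizer. The union of the positive-dimensional cosets in $V$ is a proper closed subset of $V$.
\end{theorem}

\begin{theorem}[Abramovich--Karu {\cite[Theorem 2.1]{AK00}}]\label{AK}
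A surjective morphism of complex projective varieties with geometrically integral generic fiber becomes, after modifications of its source and target, a toroidal morphism $\pi:\mc X\to\mc M$ of smooth projective varieties with simple normal crossings boundaries $\partial\mc X$ and $\partial\mc M$.
\end{theorem}

In particular, $\pi^{-1}(\partial\mc M)\subseteq\partial\mc X$, and $\pi^*\Omega^1_{\mc M}(\log\partial\mc M)$ is a subbundle of $\Omega^1_{\mc X}(\log\partial\mc X)$. It is then also a subbundle of $\Omega^1_{\mc X}(\log\pi^{-1}(\partial\mc M))$.

\begin{theorem}[Bogomolov's lemma; see {\cite[Corollary 6.9]{EV92}}]\label{Bogomolov}
If $C$ is a simple normal crossings divisor on a smooth complex projective surface, then no invertible subsheaf of $\Omega^1(\log C)$ is big.
\end{theorem}

\section{Limits of Sequences of Counterexamples}\label{sec:Limit}
Until the end of Section \ref{sec:Proof} we take $K=\C(t)$. Our goal is the following statement.

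\begin{theorem}\label{Rational}
Let $X_\nu\subseteq A_\nu\subseteq\PP^N_K$, $\nu\ge1$, be closed subvarieties of abelian varieties, with $N$ fixed and all degrees bounded. Then the number of non-special points of $X_\nu(K)$ is bounded.
\end{theorem}

Suppose that this is false. After passing to a subsequence, we have distinct non-special points $x_{\nu,1},\dots,x_{\nu,\nu}\in X_\nu(K)$. In this section we form their limit and bound its height.

\subsection{The Generic Point}
Fix a non-principal ultrafilter on $\bb N$, along which all limits in $\nu$ and $i$ are taken. Let $K^*$ be the ultrapower of $K$, indexed by $\nu$. Let $K^{**}$ be the ultrapower of $K^*$, indexed by $i$. ``For almost all $(\nu,i)$'' means for almost all $i$, for almost all $\nu$. By {\L}o\'s's theorem, finitely many algebraic data and identities over these fields descend to almost all $\nu$, or $(\nu,i)$. We often suppress the indices.

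The group laws of the $A_\nu$ have bounded degree. We therefore obtain an abelian variety $A/K^*$, distinct points $x_i=(x_{\nu,i})_\nu\in A(K^*)$, and a point $x=(x_i)_i\in A(K^{**})$.

Let $X$ be the locus of $x$ over $K^*$. Since $K^*$ is algebraically closed in $K^{**}$ and $x\notin A(K^*)$, the variety $X$ is geometrically irreducible of positive dimension. It contains almost all $x_i$, and each of its proper closed subsets misses almost all $x_i$. We translate so that $0\in X$, and replace $A$ by the abelian subvariety generated by $X$. From now on $g=\dim A$, and $X_\nu\subseteq A_\nu$ represent this new pair. Since the $x_{\nu,i}$ are not special, {\L}o\'s's theorem gives:
\begin{enumerate}
\item[(NS)] Over $\ovl{K^{**}}$, there is no irreducible $Z\ni0$ of positive dimension, abelian or constant, with $x+Z\subseteq X$.
\end{enumerate}

Put $h_\nu=\deg\omega_{A_\nu}$. If $h_\nu=0$ for almost all $\nu$, then $A$, the $x_i$ and hence $X$ are constant, contradicting (NS). So we may assume that $h_\nu\ge1$.

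\subsection{Heights}
For a place $v\in\PP^1(\C)$ put $|f|_v=e^{-\ord_vf}$. The absolute value of a tuple is the maximum over its entries. For real numbers $c_v$ depending on $(\nu,i)$, and a tuple $y$ in $K^{**}$, write
\[
\int c_v=\lim_i\lim_\nu\frac1{h_\nu}\sum_vc_v,\qquad h(y)=\int\log^+|y|_v\in[0,\infty].
\]
The derivation $D=d/dt$ preserves every local ring $\mc O_v$, \emph{including $\mc O_\infty$}. It acts on $K^*$ and $K^{**}$, and $h(Df)\le2h(f)$. The elements of finite height form a differential subfield that is algebraically closed in $K^{**}$. The same holds for the elements of height zero, which we call \emph{small}. Put
\[
F=\{f\in K^*:h(f)<\infty\}.
\]
For real $d\ge0$, let $\mc P_d\subseteq F$ be the ultraproduct of the spaces of polynomials of degree at most $dh_\nu$. Let $\mc P=\bigcup_d\mc P_d$. Then $F=\Frac\mc P$ and $D\mc P_d\subseteq\mc P_d$.

\begin{lemma}\label{DescentA}
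The abelian variety $A$ is defined over $F$.
\end{lemma}

\begin{proof}
Let $K'_\nu=K(A_\nu[3])$. We may assume that its Galois group $G$ over $K$ is independent of $\nu$. Let $K'^*$ be the ultraproduct of these fields, and let $F'\subseteq K'^*$ consist of the functions of degree $O(h_\nu)$. Then $F'$ is algebraically closed in $K'^*$ and $F'^G=F$.

By Section \ref{sec:Hodge}, $K'_\nu$ has genus $O(h_\nu)$. By Riemann--Roch it contains a function of degree $O(h_\nu)$ with a single pole, at a point unramified over $K$. This function generates $K'_\nu/K$, so $K'^*=F'\otimes_FK^*$.

Again by Section \ref{sec:Hodge}, the moduli point of $(A\times A^t)^4$ is $F'$-rational. Abelian subvarieties and homomorphisms are unchanged by regular field extensions \cite[Section 3]{Con06}. Hence $A_{K'^*}$ and its descent datum for $G$ are defined over $F'$, and Galois descent finishes the proof.
\end{proof}

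We fix a model of $A$ over $F$ and a projective embedding over $F$.

\begin{lemma}\label{ManinBound}
Let $A'/F$ be an abelian variety. Its Manin map can be scaled so that, for some $H<\infty$ and every $y\in A'(K^{**})$, each $D^j\mu_a(y)$ is represented by polynomials of degree at most $Hh_\nu$.
\end{lemma}

\begin{proof}
Clear denominators, so that all the coefficients in (M) lie in some $\mc P_H$. At each place, $y$ has integral coordinates in some standard chart, and their derivatives are integral too. So $\mu_a(y)$ has no finite poles, and its pole at $\infty$ has order at most $Hh_\nu$. Differentiation preserves both properties.
\end{proof}

\begin{proposition}\label{DescentX}
After a translation, $X$ is defined over $F$ and $x_i\in X(F)$ for almost all $i$.
\end{proposition}

\begin{proof}
We first prove an analogue of the Bloch--Ochiai theorem: for any abelian variety $A'/F$ and any $y\in A'(K^*)$, the locus $V$ of $y$ over $F$ is a coset. Dividing by the stabilizer, we may assume that it is trivial. By Lemma \ref{ManinBound}, $\mu(y)$ is defined over $F$. By Corollary \ref{BuiumCor}, $V-y$ is constant, so it is defined over $\ovl F$. Since $y$ is the only point that translates $V-y$ to $V$, it is algebraic over $F$. Thus $V$ is a point.

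Choose finitely many of the $x_i$, forming a point $b\in A^m(K^*)$, such that $X$ is defined over $F(b)$. Let $Z\subseteq A^{m+1}$ be the locus of $(b,x)$ over $F$, and let $G$ be its stabilizer. The fiber of $Z$ over $b$ is $X$, whose stabilizer is finite by (NS). So $G\cap(0\times A)$ is finite.

By Theorem \ref{Kawamata}, for almost all $i$ the image of $(b,x_i)$ lies on no positive-dimensional coset in $Z/G$. By the first paragraph, this image is $F$-rational. For two such indices $i,j$, it follows that $x_i-x_j$ is algebraic over $F$, hence $F$-rational. Translate by $-x_j$.
\end{proof}

Now $x$ is a generic point of $X/F$, and we identify $F(X)$ with $F(x)$. Let $E\subseteq K^{**}$ be the differential field generated by $x$ over $F$. Fix $\mu$ and $H$ for $A$ as in Lemma \ref{ManinBound}. Let $R\subseteq E$ be the $F$-algebra generated by all the $D^j\mu_a(x)$.

\begin{proposition}\label{Algebraic}
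The field $E$ is algebraic over $\Frac R$. In particular, its elements have finite height.
\end{proposition}

\begin{proof}
Let $V\subseteq X$ be the locus of $x$ over $\ovl{\Frac R}$. By (NS), its stabilizer is finite. By Corollary \ref{BuiumCor} and (NS) again, $V$ is a point.
\end{proof}

\subsection{Charts for the N\'eron Model}
The N\'eron models of the $A_\nu$ need not have bounded complexity. The next proposition describes their differentials using finitely many functions, at the price of logarithmic poles at a few places.

\begin{proposition}\label{Charts}
The coordinate $t$ can be chosen, for each $\nu$, so that the following holds. Let $\eps>0$. There are nonzero $Q,q\in\mc P$ with the same roots and with $\deg Q_\nu\le\eps h_\nu$, and there is a finite set of \emph{charts} $(y,I)$. Here $y$ is a transcendence basis of $F(X)/F$ and $I\subseteq\{1,\dots,\dim X\}$. For almost all $(\nu,i)$, every place $v$ has a chart such that:
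\begin{enumerate}
\item all the $y_j$, and the $q/y_j$ for $j\in I$, are integral at $v$;
\item $I=\emptyset$ unless $v$ is a root of $Q$;
\item in the cotangent space of $X_\nu$ at $x_{\nu,i}$, the image of the stalk $\omega_{A_\nu,v}$ lies in the $\mc O_v$-span of the $dy_j/y_j$ for $j\in I$ and the $dy_j$ for $j\notin I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F_0\subseteq F$ be a field of definition of $A$ and $X$ that is finitely generated over $\C$. Apply Theorem \ref{AK} to a model of $X/F_0$, obtaining $\pi:\mc X\to\mc M$. The inclusions $F_0\subseteq K^*$ and $F_0(x)\subseteq K^{**}$ give maps $b_\nu:\PP^1\to\mc M$ with lifts $x_{\nu,i}:\PP^1\to\mc X$. For almost all $(\nu,i)$, their images meet any given dense open set. Choose $t$ so that $b_\nu(\infty)\notin\partial\mc M$.

Let $m_v$ be the multiplicity of $b_\nu^*\partial\mc M$ at $v$. Then $\sum m_v=O(h_\nu)$, because $F_0\subseteq F$. For a large integer $m$, put
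\[
\Pi=\prod_{m_v>0}(t-v),\qquad Q=\prod_{m_v>m}(t-v),\qquad q=\prod_{m_v>m}(t-v)^{m_v}.
\]
These lie in $\mc P$, and $\deg Q_\nu\le\eps h_\nu$ if $m$ is large enough.

Cover $\mc X$ by finitely many affine opens $U$ with \'etale coordinates $z_1,z_2,\dots$, such that the components of $\pi^{-1}(\partial\mc M)\cap U$ are $z_1=0,\dots,z_p=0$. We may assume that each $U$ maps into a similar open subset of $\mc M$.

Fix $v$ with uniformizer $\tau$, and choose $U$ containing $x_{\nu,i}(v)$. For $j\le p$, let $c_j=\ord_vz_j(x_{\nu,i})$. Then $0\le c_j\le m_v$. The $\mc O_v$-scheme
\[
U'=\{z_j=\tau^{c_j}w_j\text{ for }j\le p\}\subseteq U\times\bb G_m^p\times\Spec\mc O_v
\]
is smooth, and its relative cotangent bundle is the pullback of $\Omega^1_{\mc X}(\log\pi^{-1}(\partial\mc M))$. The same construction for $b_\nu$ gives a scheme $\mc M'$ and a morphism $U'\to\mc M'$. This morphism is smooth by the remark after Theorem \ref{AK}.

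The pullback of $U'$ along the section $b_\nu$ is thus a smooth $\mc O_v$-scheme, and $x_{\nu,i}$ is a section of it. Its generic fiber maps to $A_\nu$, so the scheme maps to the N\'eron model. Hence the image of $\omega_{A_\nu,v}$ lies in the span of the $dz_j/z_j$ for $j\le p$ and the $dz_j$ for $j>p$.

If $m_v>m$, we use the functions $z_j$, and put the indices $j\le p$ in $I$. If $m_v\le m$, we replace $z_j$ by the $v$-unit $z_j/\Pi^{c_j}$ for $j\le p$, and take $I=\emptyset$. In both cases we then extract a basis from the spanning set. Only finitely many charts arise.
\end{proof}

We fix this choice of $t$; nothing proved so far depends on it. Write $\omega_{A_\nu}=\bigoplus_l\mc O(a_l)$ with $a_1\ge\dots\ge a_g\ge0$, so that $a_1\ge h_\nu/g$. Let $\omega_l$ be the section of $\mc O(a_l)$ whose divisor is $a_l[\infty]$. Then $\omega_l$ and $t^{a_l}\omega_l$ are global sections.

The $\omega_l$ define a basis of the invariant differentials of $A_{K^*}$, and \emph{this basis is defined over $F$}. Indeed, since $X$ generates $A$, an invariant differential is determined by its restrictions to finitely many of the spaces $T_{x_i}X$. Express such a restriction of $\omega_l$ in one fixed chart. By (iii), its coordinates are bounded at every place by the entries of the transition matrices between charts, so they lie in $F$. Note also that $\omega_1|_X\ne0$.

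\section{Differential Equations for Rational Points}\label{sec:ODE}
The field $E$ may have infinite transcendence degree over $F$. In this section we show that only small elements can be responsible for this.

\subsection{An Inequality for Free Derivatives}
Let $\xi$ be a finite tuple generating $E$ as a differential field over $F$, and put $E_j=F(\xi,D\xi,\dots,D^j\xi)$. Let $z=(z_1,\dots,z_s)$ be a transcendence basis of $E_k/E_{k-1}$. Let $\partial_1,\dots,\partial_s$ be the corresponding partial derivatives on $E_k$. Differentiating algebraic relations gives
\begin{equation}\label{eq:D}
Df=\partial_0f+\sum_{l=1}^s(\partial_lf)\,Dz_l\qquad(f\in E_k),
\end{equation}
where $\partial_0$ is a derivation of $E_k$ that extends $D|_F$. Thus $E_{k+1}=E_k(Dz)$, and $s$ is non-increasing in $k$.

We take $k\ge2$ so large that $s$ has stabilized. Then the $D^jz_l$ for $j\ge1$ are algebraically independent over $E_k$ and generate $E$ over $E_k$. For $y\in E_k^s$ put $\Delta(y)=\det(\partial_ly_j)_{1\le j,l\le s}$.

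\begin{proposition}\label{Jets}
Suppose that $s\ge1$. Let $\mc Y\subseteq E_k^s$ be a finite set on which $\Delta\ne0$. Assume that for almost all $(\nu,i)$, at every place $v$ some $y\in\mc Y$ is integral. Put
\[
\lambda_v=\max\{\log|\Delta(y)|_v:\ y\in\mc Y,\ |y|_v\le1\}.
\]
Then $\int\lambda_v\le0$.
\end{proposition}

\begin{proof}
We construct a differential polynomial whose coefficients have low degree in every $y\in\mc Y$ at once. Below, $C$ denotes constants depending only on $E_k$, $z$ and $\mc Y$.

\emph{Step 1: coefficients.} Write each Jacobian matrix $\Theta_y=(\partial_ly_j)$ as a product of elementary and diagonal matrices over $E_k$. Choose a ring $\Lambda=\mc P[r_1,\dots,r_N]\subseteq E_k$ that contains the entries of all $y$, of these matrices and of their inverses, and that is stable under $\partial_0,\dots,\partial_s$. Such a ring is obtained from generators of $E_k$ by inverting one common denominator. Put
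\[
\Phi(d)=\sum_{|\gamma|\le d}\mc P_d\,r^\gamma .
\]
Then $\Phi(d)\Phi(e)\subseteq\Phi(d+e)$ and $\partial_l\Phi(d)\subseteq\Phi(d+C)$.

Consider a subspace $U$ of a finite-dimensional $F$-subspace of $E$ which, in a basis, is an ultraproduct of finite-dimensional $\C$-vector spaces $U_\nu$. Put $\delta(U)=\lim_\nu\dim_\C U_\nu/h_\nu$. This is independent of the basis, is invariant under multiplication by $E^\times$, and satisfies
\[
\delta(U+U')+\delta(U\cap U')=\delta(U)+\delta(U').
\]
The function $\varphi(d)=\delta(\Phi(d))$ satisfies $d\le\varphi(d)\le d(d+1)^N$. Maximizing $\varphi(d)/d^{N+2}$ over the integers $d\ge d_0$, we find arbitrarily large integers $d$ such that
\begin{equation}\label{eq:Good}
\varphi(d+e)\le(1+e/d)^{N+2}\varphi(d)\quad\text{for all integers }e\ge0.
\end{equation}

\emph{Step 2: monomials.} Fix $J\ge1$. Consider variables $\zeta_{lj}$ of weight $2j-1$, for $1\le l\le s$ and $1\le j\le J$. Let $M$ be the set of exponents $\alpha=(\alpha_{lj})$ of weight at most $w$. Put
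\[
n=sJ+1,\qquad \ell_J=\sum_{j\le J}\frac1{2j-1},\qquad m=\lfloor w\ell_J/n\rfloor,
\]
\[
\df(\alpha)=(w-\wt\alpha)+\sum_{l=1}^s\Big|\sum_j\alpha_{lj}-m\Big| .
\]
We claim that if $w$ is large in terms of $J$, then
\begin{equation}\label{eq:Moment}
\|\df\|_{N+2}\le Cw/n,
\end{equation}
where the $L^{N+2}$ norm is taken for the uniform probability measure on $M$.

As $w\to\infty$, the $n$ numbers $1-\wt\alpha/w$ and $(2j-1)\alpha_{lj}/w$ become uniformly distributed on the standard simplex. That distribution is the law of $(e_0/S,e_{lj}/S)$, where the $e$'s are independent exponential variables of mean $1$ and $S$ is their sum. Moreover, $S$ is independent of these ratios and $\|S\|_{N+2}\ge n$. So it suffices to bound the $L^{N+2}$ norms of $e_0$ and of
\[
\sum_j\frac{e_{lj}}{2j-1}-\frac{\ell_J}nS=\sum_j\frac{e_{lj}-1}{2j-1}-\frac{\ell_J}n(S-n).
\]
The right side is a combination of independent centered exponential variables, and the sum of the squares of its coefficients is bounded independently of $J$. The Marcinkiewicz--Zygmund inequality now gives \eqref{eq:Moment}.

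\emph{Step 3: changes of variables.} Let $y\in\mc Y$. We pass from the variables $(D^jz)_{1\le j\le J}$ to $(\Theta_y^{-1}D^jy)_j$, and from there to $(D^jy)_j$ by applying the factors of $\Theta_y$ one at a time. For each system $\zeta$ in this chain, let $\Delta_\zeta$ be the determinant of the product of the factors applied so far. We claim that if $\zeta'$ follows $\zeta$, then
\begin{equation}\label{eq:Transition}
\Delta_{\zeta'}^{-m}\zeta'^{\,\alpha}\in\Delta_\zeta^{-m}\sum_{\beta\in M}\Phi(C\df\alpha+C\df\beta)\,\zeta^\beta\qquad(\alpha\in M).
\end{equation}
For a diagonal matrix with entries $c_l$, the only coefficient is $\prod_lc_l^{\sum_j\alpha_{lj}-m}$. For an elementary change $\zeta'_{1j}=\zeta_{1j}+c\zeta_{2j}$, the coefficient of $\zeta^\beta$ is an integer times $c^{\sum_j(\alpha_{1j}-\beta_{1j})}$. Both satisfy \eqref{eq:Transition}.

It remains to treat the first change, where $\zeta_{lj}=D^jz_l$. By \eqref{eq:D}, $D(c\zeta^\beta)$ consists of terms of weight $\wt\beta$ or $\wt\beta+1$ with coefficients $\partial_lc$, and terms of weight $\wt\beta+2$ with coefficients in $\bb Zc$. By induction on $j$,
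\[
D^jy=\Theta_yD^jz+\sum_{\wt\beta\le2j-2}c_\beta\zeta^\beta,\qquad c_\beta\in\Phi\big(C(2j-\wt\beta)\big)^s .
\]
So in each variable $\zeta'_{lj}$, a loss of weight $p\ge0$ comes with a coefficient in $\Phi(Cp)$. The same then holds for products of these variables. Since $\wt\alpha-\wt\beta\le\df\beta$, this proves \eqref{eq:Transition}.

\emph{Step 4: conclusion.} Fix a small $\eta>0$, then $J$, and then a large $d$ satisfying \eqref{eq:Good}. Put $w=\lfloor\eta^2nd\rfloor$ and
\[
U_\zeta=\Delta_\zeta^{-m}\bigoplus_{\df\alpha\le\eta d}\Phi(d)\,\zeta^\alpha\subseteq E .
\]
By \eqref{eq:Moment} and Markov's inequality, $\delta(U_\zeta)\ge(1-C\eta)|M|\varphi(d)$. If $\zeta'$ follows $\zeta$, then \eqref{eq:Transition}, \eqref{eq:Good} and \eqref{eq:Moment} give
\[
\delta(U_\zeta+U_{\zeta'})\le\sum_{\beta\in M}\varphi(d+C\eta d+C\df\beta)\le(1+C\eta)|M|\varphi(d).
\]
The number of systems $\zeta$ is independent of $\eta$, $J$ and $d$, and all the chains start at the same system. Hence, for a small enough $\eta$ independent of $J$, all the $U_\zeta$ contain a common element $P\ne0$.

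If $y\in\mc Y$ is integral at $v$, then so are all the $D^jy$. Using the expression of $P$ in those variables, we get
\[
\log|P|_v\le-m\lambda_v+d\log^+|r|_v+dh_\nu\log^+|t|_v .
\]
The product formula gives $\int\lambda_v\le(d/m)(h(r)+1)$. As $d\to\infty$ we have $m/d\to\eta^2\ell_J$, and $\ell_J\to\infty$ as $J\to\infty$.
\end{proof}

\subsection{Removing the Small Parameters}

\begin{proposition}\label{SmallBasis}
We can choose $\xi$ containing the affine coordinates of $x$ so that, for all large $k$, the extension $E_k/E_{k-1}$ has a small transcendence basis.
\end{proposition}

\begin{proof}
Let $F_1\subseteq E$ be generated by $F$ and the small elements of $E$. Let $X'\subseteq X$ be the locus of $x$ over $F_1$. Choose a small tuple $u$ such that $X'$ is defined over $F(u)$, and take $\xi=(x,u,Du)$.

Choose $z$ among the entries of $D^k\xi$, using as many small entries as possible. Say that $z_1,\dots,z_p$ are small and that the other $p'=s-p$ are $k$th derivatives of coordinates of $x$. Suppose that $p'>0$.

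For $l>p$, the map $f\mapsto\partial_lD^kf$ is a derivation $F(u,x)\to E_k$. It kills $F(u)$, because $D^kF(u)\subseteq E_{k-1}$. It therefore defines a vector
\[
e_l\in T_xX'\otimes E\subseteq\Lie(A)\otimes E.
\]
These $p'$ vectors are independent by the choice of $z$. Let $\mathbf p$ be the tuple of maximal minors of the matrix $(\omega_j(e_l))$. It is the Pl\"ucker vector of their span.

Let $\eps>0$ and apply Proposition \ref{Charts}. Given a chart $(y,I)$, put
\[
\tilde y_j=D^ky_j\quad(j\notin I),\qquad \tilde y_j=D^{k-1}(Q\,Dy_j/y_j)\quad(j\in I).
\]
These elements of $E_k$ are integral at each place where the chart applies. For $l>p$, the derivative $\partial_l\tilde y_j$ equals $dy_j(e_l)$ in the first case and $Q\,dy_j(e_l)/y_j$ in the second.

Let $\mc Y$ consist of all tuples $(z_1^{\pm1},\dots,z_p^{\pm1},\tilde y_{j_1},\dots,\tilde y_{j_{p'}})$ with $\Delta\ne0$. Since the $\omega_j$ are global sections, Proposition \ref{Charts}(iii) gives
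\[
\lambda_v\ge\log|\mathbf p|_v-p'\log^+|1/Q|_v-2\sum_{l\le p}\log^+|z_l|_v .
\]
By Proposition \ref{Jets}, $\int\log|\mathbf p|_v\le p'\eps$. As $\eps$ is arbitrary, the ratios of the entries of $\mathbf p$ are small. Hence the span of the $e_l$ is defined over $F_1$.

It follows that a nonzero invariant vector field defined over $F_1$ is tangent to $X'$ at its generic point $x$. In characteristic $0$, this forces the geometric component of $X'$ through $x$ to have a stabilizer of positive dimension. This contradicts (NS).
\end{proof}

Fix $\xi$, $k$ and a small $z$ as in Proposition \ref{SmallBasis}, with $k$ so large that $\mu(x)$ is defined over $E_k$. By \eqref{eq:D}, $R$ lies in the polynomial ring $E_k[D^jz_l:j\ge1]$. The \emph{coefficients} of an element of $R$ are its coefficients in this ring.

\begin{proposition}\label{Coefficients}
Every finite tuple of coefficients of the elements $D^j\mu_a(x)$ has height at most $H$.
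\end{proposition}

\begin{proof}
Put $\tau=(t^{-\lfloor Hh_\nu\rfloor})_\nu\in F$. Let $\tau_v=1$ for finite $v$ and $\tau_\infty=\tau$. Define
\[
\mc B=\Big\{f\in E:\int\log^+|\tau_vf|_v=0\Big\}.
\]
This is a vector space over the small elements of $E$. It contains the $D^j\mu_a(x)$ by Lemma \ref{ManinBound}, and every tuple in it has height at most $H$. If $s=0$ we are done.

Let $j\ge1$ and $f\in E_{k+j}$, and let $\partial$ be the partial derivative with respect to $D^jz_l$. Suppose that $\partial f\ne0$. Apply Proposition \ref{Jets} at level $k+j$. Take for $\mc Y$ the tuples $D^j(z_1^{\pm1},\dots,z_s^{\pm1})$, together with those obtained by replacing the $l$th entry with $f$ or $1/f$. Then
\[
\lambda_v\ge\max\{0,\log|\partial f|_v-2\log^+|f|_v\}-2\sum_{l'}\log^+|z_{l'}|_v .
\]
Since $z$ is small, we obtain $\int\max\{0,\log|\partial f|_v-2\log^+|f|_v\}=0$.

Apply this to $f$ at the finite places and to $\tau f$ at $\infty$. It shows that $\partial$ preserves $\mc B\cap E_{k+j}$. The $D^jz_l$ are small. So by Taylor's formula, if a polynomial in $D^jz$ over $E_{k+j-1}$ lies in $\mc B$, then so do its coefficients. Descending induction on $j$ finishes the proof.
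\end{proof}

\section{Poles of the Derivatives of the Manin Map}\label{sec:Poles}
We now show that the tuples $W_j=(D^l\mu_a(x))_{a,\,l\le j}$ have poles of unbounded order. In this section, a \emph{seminorm} is multiplicative, non-archimedean and trivial on $F$.

\begin{lemma}\label{Contract}
Let $\Omega'/\Omega$ be a finite extension of non-archimedean valued fields of residue characteristic $0$. If a derivation satisfies $|Df|\le|f|$ on $\Omega$, then it does so on $\Omega'$.
\end{lemma}

\begin{proof}
We may assume that the fields are complete. The extension is tame, so it is a tower of extensions $\Omega(y)$ of two kinds. In the first, the extension is unramified and $y$ lifts a generator of the residue field. In the second, $y^p\in\Omega$ and $|y|\notin|\Omega|$ for a prime $p$. In both cases, differentiating the minimal polynomial gives $|Dy|\le|y|$, and the basis of powers of $y$ is orthogonal.
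\end{proof}

Let $x^{(1)},x^{(2)},\dots$ be the affine coordinates of $x$. By Proposition \ref{Algebraic}, there is a nonzero $G\in R$ such that $R'=R[1/G][x^{(1)},x^{(2)},\dots]$ is integral over $R[1/G]$ and stable under $D$.

\begin{proposition}\label{Growth}
Let $j_0,N\ge1$. There is $j\ge j_0$ such that every seminorm on $R$ with $|G|\ne0$ satisfies
\[
N\log^+|W_{j_0}|\le\log^+|W_j|+\log^+(1/|G|).
\]
\end{proposition}

\begin{proof}
Otherwise, choose a counterexample $|\cdot|_j$ for each $j$. After raising it to a power, we have $|W_{j_0}|_j=e$, $|W_j|_j\le e^N$ and $|G|_j\ge e^{-N}$. The limit along an ultrafilter is a seminorm on $R$ with
\[
|W_{j_0}|=e,\qquad|G|\ne0,\qquad|W_j|\le e^N\ \text{ for all }j .
\]
Put $\|f\|=\sup_l|D^lf|$ for $f\in R$. This is finite, because $D$ does not raise the degree of a polynomial in the generators of $R$. It is the Gauss norm of the Taylor series $\sum_l(D^lf)T^l/l!$, so it is a seminorm. By construction, $\|Df\|\le\|f\|$.

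The kernel $\mathfrak p$ of $\|\cdot\|$ is a differential prime ideal that does not contain $G$. Let $\mathfrak q$ be a prime of $R'$ above $\mathfrak p$. It is minimal over $\mathfrak pR'$, so it is also differential. Extend $\|\cdot\|$ to the finite extension $\Omega'=\Frac(R'/\mathfrak q)$ of $\Frac(R/\mathfrak p)$. By Lemma \ref{Contract}, $D$ preserves the valuation ring of $\Omega'$.

The image of $x$ in $A(\Omega')$ has integral coordinates in some standard chart. By (M), all the $D^l\mu_a(x)$ are then integral for $\|\cdot\|$. This contradicts $\|W_{j_0}\|\ge e$.
\end{proof}

For a tuple $T$ of rational functions on a curve $S$, let $\deg_ST$ be the degree of its polar divisor on the smooth projective model of $S$.

\begin{corollary}\label{Dominate}
Let $T$ be a finite tuple in $E_k$ and let $\eps>0$. There is a tuple $W$ in $E_k$ with $h(W)\le H$, and an affine model $Y^\circ$ of $E_k/F$ on which $T$ and $W$ are regular, such that
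\[
\deg_ST\le\eps\deg_SW
\]
for every irreducible curve $S\subseteq Y^\circ$ over any algebraically closed extension of $F$.
\end{corollary}

\begin{proof}
By Proposition \ref{Algebraic}, we can choose $j_0$ so that $G\in F[W_{j_0}]$ and each entry of $T$ is a root of a nonzero polynomial over $F[W_{j_0}]$. Let $\Sigma\subseteq F[W_{j_0}]$ consist of $G$ and the leading coefficients of these polynomials.

Choose a model $Y^\circ=\Spec R_0$ with $R_0$ stable under $\partial_0,\dots,\partial_s$ and containing $T$ and $\mu(x)$. Then $R\subseteq R_0[D^jz_l]$. After localizing, each element of $\Sigma$ has a coefficient that is a unit of $R_0$.

Each point $p$ of the smooth projective model of $S$ defines a seminorm on $R_0$. We extend it to $R_0[D^jz_l]$ by the Gauss norm, and put $\deg_Sf=\sum_p\log^+|f|_p$. For $f\in\Sigma$, the product formula for a unit coefficient gives $\sum_p\log|f|_p\ge0$. Hence
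\[
\sum_p\log^+(1/|f|_p)\le\deg_Sf\le C\deg_SW_{j_0},
\]
where $C$ depends only on $T$ and $G$. The equations satisfied by the entries of $T$ then give $\deg_ST\le C'\deg_SW_{j_0}$. Summing Proposition \ref{Growth} over $p$ gives $(N-C)\deg_SW_{j_0}\le\deg_SW_j$.

Take $N$ large, and let $W$ be the tuple of coefficients of $W_j$. Then $\deg_SW=\deg_SW_j$, and $h(W)\le H$ by Proposition \ref{Coefficients}.
\end{proof}

\section{Sections of Auxiliary Surfaces}\label{sec:Surfaces}
In this section we prove two opposing inequalities. Both concern the product of the degree of a curve with the self-intersection of its sections, divided by the number of sections.

\subsection{A Lower Bound}
For a nonzero rational $1$-form $\theta$ on a smooth surface, $\divv\theta$ denotes the largest divisor $L$ such that $\theta$ is a section of $\Omega^1(-L)$.

\begin{proposition}\label{Lower}
Let $\mc S\to\PP^1$ be a smooth complex projective surface with a fiber $f$ and distinct sections $C_1,\dots,C_n$. Let $P_1,P_2$ be nef divisors whose supports contain no $C_i$. Let $\lambda$ be a positive integer, and let $\sigma\ge\lambda$, $e>0$ and $b\ge0$ satisfy
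\[
C_i^2\ge-\sigma,\qquad P_j\cdot f\le e,\qquad P_1\cdot C_i=P_2\cdot C_i\le b .
\]
Suppose that a nonzero rational $1$-form $\theta$ satisfies $\divv\theta\ge\lambda f+P_2-P_1$ and pulls back to zero on each $C_i$. Then
\[
\frac{\sigma e}n\ge\frac{\lambda^2}{10\lambda+8b}.
\]
\end{proposition}

\begin{proof}
Put $\kappa=\sigma e/n$ and $L=\lambda f+P_2-P_1$. We may assume that $\kappa<\lambda$.

The divisors $P=P_1+P_2$ and $Z=\sum C_i+\sigma f$ are nef. The class $nP-(P\cdot f)Z$ is orthogonal to $f$, so its square is non-positive by the Hodge index theorem. Hence
\[
2P_1\cdot P_2\le P^2\le2(P\cdot f)(P\cdot Z)/n\le8e(b+\kappa).
\]
It follows that $L^2\ge-2\lambda e-8e(b+\kappa)$.

View $\theta$ as a section of $\Omega^1(-L)$. Through a point where this section is nonzero there is only one integral curve. So it vanishes wherever two of the $C_i$ meet. After blowing up such a point, we may therefore add the exceptional curve to $L$. Repeat this until the strict transforms $\tilde C_i$ are disjoint.

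Let $\mc E$ be the sum of the total transforms of the exceptional curves, and let $\tilde C=\sum\tilde C_i$. Then $\divv\theta\ge L+\mc E$. As $\theta$ pulls back to zero on $\tilde C$, it defines an inclusion
\begin{equation}\label{eq:Log}
\mc O(L+\mc E+\tilde C)\hookrightarrow\Omega^1(\log\tilde C).
\end{equation}
If $n_p\ge2$ of the sections pass through the center $p$ of a blowup, then
\[
(\mc E+\tilde C)^2=\sum_iC_i^2+\sum_p(n_p-1)\ge-n\sigma,\qquad L\cdot(\mc E+\tilde C)=n\lambda .
\]
Put $M=L+(\lambda/\sigma)(\mc E+\tilde C)$. Then $M\cdot f\ge e(\lambda/\kappa-1)>0$, and
\[
M^2\ge L^2+\frac{n\lambda^2}\sigma\ge e\Big(\frac{\lambda^2}\kappa-10\lambda-8b\Big).
\]
If the right side were positive, then $M$ would be big. Since $\lambda/\sigma\le1$, so would $L+\mc E+\tilde C$. By \eqref{eq:Log}, this contradicts Theorem \ref{Bogomolov}.
\end{proof}

\subsection{An Upper Bound}
Let $S\subseteq\bb A^a_K$ be a geometrically integral curve, with closure $\mc S_0\subseteq\PP^1\times\PP^a$. The \emph{surface of $S$} is the minimal resolution $\mc S$ of the normalization of $\mc S_0$. For $p\in K^a$ put $\operatorname{ht}(p)=\sum_v\log^+|p|_v$.

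\begin{lemma}\label{Adjunction}
Suppose that $G_1,\dots,G_{a-1}\in\C[t][y_1,\dots,y_a]$ vanish on $S$, and that their differentials in $y$ are independent at $p\in S(K)$. Then the section $C\subseteq\mc S$ defined by $p$ satisfies
\[
-C^2\le\sum_j\big(\deg_tG_j+\operatorname{ht}(p)\deg_yG_j\big).
\]
\end{lemma}

\begin{proof}
Let $\mc L$ be the pullback to $\mc S$ of $K_{\PP^1\times\PP^a}+\sum\divv G_j$, where the $G_j$ are bihomogenized. Adjunction at the generic point gives $\mc L\simeq K_{\mc S}+\Delta$, for a divisor $\Delta$ whose support does not contain $C$. We claim that $\Delta\ge0$.

Work at the generic point of a curve in $\mc S_0$, and let $\mc I$ be the ideal of $\mc S_0$. Adding elements of $\mc I^2$ to the $G_j$ does not change $\Delta$. By prime avoidance, we may thus assume that they define a complete intersection $V$. The normalization of $\mc S_0$ is finite over $V$, and the trace map sends its dualizing sheaf into that of $V$. Hence $\Delta$ has a non-negative coefficient along every curve that is not contracted in $\mc S_0$.

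On a contracted curve, $\mc L$ has degree $0$, and $K_{\mc S}$ has non-negative degree by minimality. The negativity lemma \cite[Lemma 3.39]{KM98} now gives $\Delta\ge0$. Thus $-C^2=K_{\mc S}\cdot C+2\le\mc L\cdot C+2$, and the lemma follows since $K_{\PP^1\times\PP^a}\cdot C\le-2$.
\end{proof}

Let $r\ge1$ be the transcendence degree of $E_k/F$. The constant in the next proposition depends only on $r$.

\begin{proposition}\label{Upper}
Let $y\in E_k^a$ generate $E_k/F$. Let $Y\subseteq\bb A^a_F$ be its locus, and let $Y^\circ\subseteq Y$ be a dense open subset. There are $\sigma\ge1$, $n\ge1$ and indices $i_1,\dots,i_n$, which may be taken in any given member of the ultrafilter, such that the following holds for almost all $\nu$. There is a geometrically integral curve $S_\nu\subseteq Y_\nu$ such that:
\begin{enumerate}
\item the $y_{\nu,i_l}$ are distinct smooth points of $S_\nu\cap Y^\circ_\nu$, and $\omega_1|_{S_\nu}\neq0$;
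\item their sections in the surface of $S_\nu$ have self-intersection at least $-\sigma h_\nu$;
\item $\sigma\deg(S_\nu)/n\le12\,r\,r!\,3^r(h(y)+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $b=h(y)+1$. Fix $a-r$ polynomials over $\mc P$ that vanish on $Y$ and have independent differentials at $y$. Shrink $Y^\circ$ so that these differentials are independent on it, and so that the pullback of $\omega_1$ is regular and nowhere zero on it.

Let $V_w$ be the space of functions on $Y$ given by polynomials of degree at most $w$. Take $w$ large, and put $n_0=\dim V_w$ and $e=2w+1$. Then $n_0\ge\deg(Y)w^r/(2\,r!)$. For $i$ in any member of the ultrafilter, the points $y_i\in Y^\circ(F)$ of height less than $b$ are Zariski dense. So we can choose $n_0$ of them for which the evaluation map $V_w\to F^{n_0}$ is bijective. Multiplying the squares of the interpolating functions by linear polynomials, we see that $V_e$ surjects onto the first order neighborhoods of these $n_0$ points.

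Now pass to $\nu$. A basis of $V_e$ consisting of monomials gives a generically surjective evaluation map
\[
\mc O_{\PP^1}^{\dim V_e}\longrightarrow\bigoplus_i\mc O_{\PP^1}(e\operatorname{ht}(y_{\nu,i})).
\]
Its kernel is $\bigoplus\mc O(-c_j)$, with $c_j\ge0$ and $\sum c_j\le n_0ebh_\nu$. The summands with $c_j\le2ebh_\nu$ span a $K$-subspace $U$ of codimension at most $n_0/2$ in the generic fiber of the kernel. That generic fiber surjects onto the sum of the $n_0$ cotangent spaces. Hence $U$ surjects onto the cotangent space at each of at least $n_0/2$ of the points. Call these points good.

Let $G_1,\dots,G_{r-1}$ be general $\C$-linear combinations of the generators of those summands. They satisfy $\deg_yG_j\le e$ and $\deg_tG_j\le2ebh_\nu$. Also $\omega_1\wedge dG_1\wedge\dots\wedge dG_{r-1}\ne0$ at every good point.

Each good point is then a smooth point of a unique component of $Y_\nu\cap\{G_1=\dots=G_{r-1}=0\}$, and this component is a geometrically integral curve. By B\'ezout's theorem, the degrees of these curves add up to at most $\deg(Y)e^{r-1}$. So one of them, $S_\nu$, contains $n$ good points with
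\[
\deg(S_\nu)/n\le2\deg(Y)e^{r-1}/n_0\le4\,r!\,3^r/e .
\]
The set of these $n$ indices is the same for almost all $\nu$.

Finally apply Lemma \ref{Adjunction}. Each $G_j$ contributes at most $3ebh_\nu$. The fixed equations of $Y$ contribute at most $ebh_\nu$ in total, since $w$ is large. So we may take $\sigma=3reb$.
\end{proof}

\section{Uniform Bounds over the Rational Function Field}\label{sec:Proof}
We now combine the previous sections.

\begin{proof}[Proof of Theorem \ref{Rational}]
Apply Proposition \ref{Charts} with $\eps=1/(2g)$. Put $\lambda=a_1-\deg Q$, so that $h_\nu/(2g)\le\lambda\le h_\nu$. In a chart $(y,I)$, write
\[
\omega_1|_X=\sum_{j\notin I}c_j\,dy_j+\sum_{j\in I}c_j\frac{dy_j}{y_j},\qquad c_j\in F(X).
\]

\emph{Step 1: a fixed set of functions.} To each chart we attach the tuple of elements of $E_k$
\begin{equation}\label{eq:Finite}
1,\ t,\ t^\lambda,\ Q,\ c_j,\ y_j;\qquad Dy_j\ \ (j\notin I);\qquad q/y_j,\ \ Q\,Dy_j/y_j\ \ (j\in I).
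\end{equation}
If $I=\emptyset$, we also attach the tuple
\begin{equation}\label{eq:Infinite}
1,\ t^{-1},\ t^{-\lambda},\ t^\lambda Qc_j,\ y_j,\ t^2Dy_j .
\end{equation}
Denote these finitely many tuples by $T_\alpha$. For almost all $(\nu,i)$, at every place some $T_\alpha$ is integral. This follows from Proposition \ref{Charts}, applied to $\omega_1$ at the finite places and to $t^{a_1}\omega_1$ at $\infty$.

Write $\otimes$ for the tuple of all products of entries, and put
\[
T'=\bigotimes_\alpha T_\alpha^{\otimes6},\qquad T''=\bigcup_\alpha\bigotimes_{\beta\ne\alpha}T_\beta^{\otimes6}.
\]
Every non-archimedean absolute value satisfies
\begin{equation}\label{eq:Min}
\log|T'|-\log|T''|=6\min_\alpha\log|T_\alpha| .
\end{equation}
In particular, $\operatorname{ht}(T')=\operatorname{ht}(T'')\le b_0h_\nu$ for almost all $(\nu,i)$, where $b_0=h(T')+1$. Fix also a tuple $T_0$ that generates $E_k/F$.

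\emph{Step 2: the surface.} Let $\eta>0$. Corollary \ref{Dominate}, applied to $T'\cup T''$ and $\eta$, gives $W$ and $Y^\circ$. Consider the tuple
\[
\mathbf y=T'\otimes T''\otimes(1,T_0,W).
\]
Its height is at most $b_1=2b_0+h(T_0)+H$, which is \emph{independent of $\eta$}. Shrink $Y^\circ$ to an open subset of the locus $Y$ of $\mathbf y$ on which all the nonzero functions above are units. Apply Proposition \ref{Upper} to $\mathbf y$.

The curves $S_\nu$ have bounded degree, so they define a curve over $K^*$. By Corollary \ref{Dominate} and {\L}o\'s's theorem, for almost all $\nu$ we have
\[
\deg_{S_\nu}T',\ \deg_{S_\nu}T''\le\eta\deg S_\nu .
\]
Let $\mc S$ be the surface of $S_\nu$, with sections $C_1,\dots,C_n$. Let $P_1$ and $P_2$ be the polar divisors of $T'$ and $T''$ on $\mc S$. Since $\mathbf y$ is a Segre product, $T'$ and $T''$ define morphisms from $\mc S$ to projective spaces, and $P_1,P_2$ are pullbacks of hyperplanes. So they are nef, and
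\[
P_j\cdot f\le\eta\deg S_\nu,\qquad P_1\cdot C_i=P_2\cdot C_i\le b_0h_\nu .
\]
Here $f$ is the fiber over $\infty$.

\emph{Step 3: the form.} The derivation $D:F(X)\to E_k$ is determined by its values on the coordinates of $x$. So for almost all $\nu$ it induces a derivation $D:K(X_\nu)\to K(Y_\nu)$ extending $d/dt$. Let $d$ now denote the differential over $\C$. The map $u\mapsto du-(Du)\,dt$ is a $K$-linear derivation on $K(X_\nu)$, so it induces a linear map
\[
\Omega^1_{K(X_\nu)/K}\longrightarrow\Omega^1_{K(Y_\nu)/\C}.
\]
Let $\theta$ be the pullback to $\mc S$ of the image of $Q\omega_1$. In every chart,
\begin{equation}\label{eq:Theta}
\theta=\sum_{j\notin I}Qc_j\,(dy_j-Dy_j\,dt)+\sum_{j\in I}c_j\Big(Q\frac{dy_j}{y_j}-\frac{Q\,Dy_j}{y_j}\,dt\Big).
\end{equation}
We have $\theta\ne0$, since $\omega_1|_{S_\nu}\ne0$. On each $C_i$ the function $Dy_j$ restricts to the $t$-derivative of $y_j$, so $\theta$ pulls back to zero there.

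Let $\Gamma\subseteq\mc S$ be a prime divisor, and let $m_\alpha\ge0$ be the largest pole order along $\Gamma$ of an entry of $T_\alpha$. We claim that for every $\alpha$,
\begin{equation}\label{eq:Order}
\ord_\Gamma\theta\ge\lambda\ord_\Gamma f-6m_\alpha .
\end{equation}
Note that the differential of an entry of $T_\alpha$ has a pole of order at most $2m_\alpha$.

Suppose that $T_\alpha$ has the form \eqref{eq:Finite}. For $j\in I$, the form $dy_j/y_j$ has at most a simple pole. If $m_\alpha=0$, it can have one only where $q$ vanishes, and then $Q$ vanishes too. So in all cases $Q\,dy_j/y_j$ has a pole of order at most $2m_\alpha$. By \eqref{eq:Theta}, $\theta$ has a pole of order at most $5m_\alpha$. Finally $\lambda\ord_\Gamma f\le m_\alpha$, because $t^\lambda$ is an entry.

Suppose that $T_\alpha$ has the form \eqref{eq:Infinite}. Then
\[
t^\lambda\theta=\sum_j(t^\lambda Qc_j)\big(dy_j+t^2Dy_j\,d(t^{-1})\big)
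\]
has a pole of order at most $4m_\alpha$, and $\ord_\Gamma t^{-\lambda}\ge\lambda\ord_\Gamma f-m_\alpha$. This proves \eqref{eq:Order}.

By \eqref{eq:Min} and \eqref{eq:Order}, $\divv\theta\ge\lambda f+P_2-P_1$.

\emph{Step 4: the contradiction.} Apply Proposition \ref{Lower} with the parameters $\sigma h_\nu$, $\eta\deg S_\nu$ and $b_0h_\nu$. After dividing by $h_\nu$ and using Proposition \ref{Upper}(iii), we get
\[
\frac1{4g^2(10+8b_0)}\le\eta\,\frac{\sigma\deg S_\nu}n\le12\,r\,r!\,3^r(b_1+1)\,\eta .
\]
None of $g,r,b_0,b_1$ depends on $\eta$. For small $\eta$ this is a contradiction.
\end{proof}

\section{Reducing to the Rational Function Field}
We finally deduce the results of the introduction. Here ``bounded'' means bounded in terms of $g$, $d$ and $\gon(B)$. We may take $k$ algebraically closed. An extension of $K$ of bounded degree has bounded gonality, so we may also assume that the geometric components of $X$ are defined over $K$, and treat them separately.

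Thus let $X$ be geometrically irreducible with $X(K)\ne\emptyset$. Translate so that $0\in X$, and replace $A$ by the abelian subvariety that $X$ generates. Then $\deg_LA$ is bounded \cite[Section 2]{GGK21}.

\begin{proof}[Proof of Theorem \ref{Main}]
The data, together with a map $B\to\PP^1$ of degree $\gon(B)$ and any finite set of points, are defined over a countable algebraically closed field $k_0\subseteq k$. This field embeds in $\C$. Being special is insensitive to an extension of algebraically closed constant fields. Indeed, the abelian subvarieties and $A_0$ do not change \cite{Con06}, and the constant points $c\in A_0$ with $x+c\in X$ form a closed set defined over $k_0$. So we may take $k=\C$.

Let $X'\subseteq A'$ be the Weil restrictions of $X\subseteq A$ from $K$ to $\C(t)$. Over the algebraic closure, they are the products of the $\gon(B)$ conjugates of $X$ and of $A$. The product of the conjugates of $L^3$ descends to $A'$. It embeds $X'\subseteq A'$ with bounded degrees in a projective space of bounded dimension.

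We have $X'(\C(t))=X(K)$. If $Z\ni0$ is an abelian or constant subvariety of $A'$ of positive dimension, then so is one of its projections to the factors. Hence a non-special point of $X$ gives a non-special point of $X'$. Theorem \ref{Rational} now gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cosets}]
Each $x\in X(K)$ lies in a coset $x+A'$ that is maximal among the cosets in $X_{\ovl K}$. By a theorem of Bogomolov \cite{Bog80}, the degree of a maximal coset is bounded. The number of abelian subvarieties of $A_{\ovl K}$ of bounded degree is bounded, since they are rigid and $A$ lies in a bounded family; compare \cite{GGK21}. After an extension of $K$ of bounded degree, they are all defined over $K$.

Fix such an $A'$, and let $Z=\{z:z+A'\subseteq X\}$. As an intersection of translates of $X$, it has bounded degree. The complement $A''$ of $A'$ with respect to $L$ has bounded degree, and $A''\to A/A'$ is an isogeny of bounded degree. So $Z/A'$, which is the image of $Z\cap A''$, has bounded degree for the norm of $L|_{A''}$.

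The quotient $A/A'$ has no isotrivial factor. If $x+A'$ is maximal, then the image of $x$ is therefore a non-special point of $Z/A'$. By Theorem \ref{Main}, the number of maximal cosets that meet $X(K)$ is bounded.

Now return to the original field $K$, and suppose that $X(K)$ is finite. If $x\in X(K)$ and $x+A'\subseteq X$, then $A'\cap A(K)$ is a finite group, so it consists of torsion points. By \cite[Theorem 1.1]{LY26}, the torsion subgroup of $A(K)$ has bounded order. Hence each of our cosets contains a bounded number of points of $X(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Curves}]
If the curve has a rational point, use it to embed the curve in its Jacobian, where it has degree $g$. No translate of the curve is an abelian subvariety or constant, so no point is special. Apply Theorem \ref{Main}.
\end{proof}

\end{document}
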